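\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}

\newcommand{\rt}{\mathrm{RT}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Locating phase transitions in Ramsey--Tur\'an theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ramsey--Tur\'an number $\rt(n,H,m)$ is the largest number of edges in an $H$-free graph of order $n$ with no independent set of more than $m$ vertices. We study where its density drops as $m$ decreases from $o(n)$ to $n^{1-\eps}$. For the even clique $K_{2s}$, the drop was known to take place in the range $m=n\exp(-(\log n)^{\beta+o(1)})$ with $1/2\le\beta\le 1-1/s$. We show that $\beta=1/2$ for every $s$. This follows from an Erd\H os--Stone type theorem that holds for all forbidden graphs, any number of colours and every $m$. We then show that $1/2$ is only the first of infinitely many critical exponents. The exponent of the octahedron $K_{2,2,2}$ is $1/3$. More generally, for every complete multipartite graph $H$ and every $r$, we determine whether the $K_r$-density of $H$-free graphs vanishes in this range, and at which exponent. Each of $1/2,1/3,1/4,\ldots$ occurs.
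\end{abstract}

\maketitle

\section{Introduction and results}

The extremal graphs in Tur\'an's theorem are made of a few huge independent sets. Ramsey--Tur\'an theory, which goes back to Erd\H os and S\'os~\cite{ES}, asks how many edges are possible once such sets are forbidden. Let $\rt(n,H,m)$ be the largest size of an $n$-vertex $H$-free graph $G$ with $\alpha(G)\le m$, and write $\pi(r):=\frac12(1-\frac1r)$. For cliques and $m=o(n)$ the answer is classical~\cite{BE,EHSS,ES,Sz}: for $s\ge2$,
\[
\rt(n,K_{2s-1},o(n))=\pi(s-1)n^2+o(n^2),\qquad
\rt(n,K_{2s},o(n))=\frac12\cdot\frac{3s-5}{3s-2}\,n^2+o(n^2).
\]
The first value is attained by a \emph{join} of sparse graphs, that is, their disjoint union together with all edges between different ones. The second needs the geometric graph of Bollob\'as and Erd\H os~\cite{BE}. See~\cite{SS} for a survey.

Geometric constructions cease to exist when $m$ is somewhat smaller than $n$, and the density then drops. Such a drop is called a \emph{phase transition}, and our aim is to locate these transitions. Throughout, $\omega(n)$ is any function that tends to infinity and is at most $\log\log n$, and
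\[
f_\beta(n):=n\exp\big(-\omega(n)(\log n)^\beta\big).
\]

\subsection{Even cliques, and an Erd\H os--Stone theorem at every scale}
Sudakov~\cite{Su} proved that $\rt(n,K_4,f_{1/2}(n))=o(n^2)$. Balogh, Hu and Simonovits~\cite{BHS} showed that the density for $K_{2s}$ has fallen to $\pi(s-1)$ when $m=f_{1-1/s}(n)$. In the other direction, the construction of Fox, Loh and Zhao~\cite{FLZ} shows that the density keeps its classical value as long as $m=n\exp(-o(\sqrt{\log n/\log\log n}))$. Thus the critical exponent was known to lie between $1/2$ and $1-1/s$. This window is discussed by Kim, Kim and Liu~\cite{KKL}, whose paper is our starting point. We show that the exponent does not depend on $s$.

\begin{theorem}\label{thm-even}
For every $s\ge2$, we have $\rt(n,K_{2s},f_{1/2}(n))=\pi(s-1)n^2+o(n^2)$.
\end{theorem}

The reason is the following property of all dense graphs. As far as small subgraphs can tell, a graph with many copies of $K_r$ contains a join of $r$ large induced subgraphs.

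\begin{theorem}\label{thm-join}
For all $k,h\ge1$, $r\ge2$ and $\gamma>0$ there is $C$ such that the following holds for large $n$. Let $G$ be a $k$-edge-coloured $n$-vertex graph with at least $\gamma n^r$ copies of $K_r$. Then there are disjoint vertex sets $U_1,\ldots,U_r$, each of size at least $ne^{-C\sqrt{\log n}}$, and colours $\psi(ij)$ for $i<j$, with the following property. Form the join of the coloured graphs $G[U_1],\ldots,G[U_r]$, using colour $\psi(ij)$ between $U_i$ and $U_j$. Then every coloured subgraph of this join with at most $h$ vertices has a copy in $G$.
\end{theorem}

A graph is \emph{$(H_1,\ldots,H_k)$-free} if its edges can be $k$-coloured so that no colour $i$ contains $H_i$, and $\rt(n,H_1,\ldots,H_k,m)$ is defined accordingly. Let $J(x,m)$ be the largest $r$ for which there is an $(H_1,\ldots,H_k)$-free join of $r$ graphs, each having at least $x$ vertices and independence number at most $m$. This is a Ramsey-type quantity, and it is bounded by Ramsey's theorem.

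\begin{corollary}\label{cor-ESS}
Let $H_1,\ldots,H_k$ be graphs, and let $m=m(n)$ satisfy $J(n,m)\ge1$. Then
\[
\pi\big(J(n,m)\big)-o(1)\le\frac{\rt(n,H_1,\ldots,H_k,m)}{n^2}\le\pi\big(J(f_{1/2}(n),m)\big)+o(1).
\]
\end{corollary}

So joins are asymptotically optimal, except in narrow windows around the points where $J$ jumps. By~\cite{FLZ}, the exponent $1/2$ cannot be lowered. We list three explicit cases. Let $Q(p,x)$ be the least independence number of a $K_p$-free graph with at least $x$ vertices. Let $a(H)$ be the \emph{vertex arboricity} of $H$, the least number of induced forests that partition $V(H)$.

\begin{corollary}\label{cor-explicit}
The following hold, each up to an error of $o(n^2)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $s>p\ge2$ and $Q(p+1,n)\le m<Q(p,f_{1/2}(n))$, then $\rt(n,K_s,m)=\pi\big(\lfloor\frac{s-1}{p}\rfloor\big)n^2$.
\item If $a(H)\ge2$, then $\rt(n,H,f_{1/2}(n))=\pi(a(H)-1)n^2$.
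\item If $s\ge2$, then $\rt(n,K_3,K_{2s-1},f_{1/2}(n))=\pi(R(3,s)-1)n^2$ and\\ $\rt(n,K_3,K_{2s},f_{1/2}(n))=\pi(R(3,s))n^2$.
\end{enumerate}
\end{corollary}

Upper bounds as in (i), with an exponent tending to $1$ as $s$ grows, are due to Balogh, Hu and Simonovits~\cite{BHS}. The case $a(H)=2$ of (ii) is due to Sudakov~\cite{Su}. Part (iii) was proved in~\cite{KKL} with $f_{1-1/s}$ in place of $f_{1/2}$.

\subsection{A hierarchy of earlier transitions}
By Corollary~\ref{cor-explicit}(ii), every graph has completed its geometric phase when the exponent reaches $1/2$. Can this happen earlier? The natural test case is the octahedron $K_{2,2,2}$. Erd\H os, Hajnal, S\'os and Szemer\'edi~\cite{EHSS} asked whether $\rt(n,K_{2,2,2},o(n))=o(n^2)$, and Sudakov's theorem gives $o(n^2)$ at $m=f_{1/2}(n)$. We show that the transition is at neither of these two places. The octahedron is the case $r=2$ of the next result.

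\begin{theorem}\label{thm-oct}
Let $r\ge2$, and let $H$ be a complete $(r+1)$-partite graph whose smallest class has exactly $r$ vertices. Then
\[
\rt(n,H,f_{1/3}(n))=\pi(r-1)n^2+o(n^2).
\]
On the other hand, there is $c>0$ such that for large $n$,
\[
\rt\Big(n,H,\,n\exp\big(-c(\log n)^{1/3}(\log\log n)^{-2/3}\big)\Big)\ge(\pi(r-1)+c)n^2.
\]
\end{theorem}

The full picture appears when one counts cliques, as was done by Balogh, Liu and Sharifzadeh~\cite{BLS}. Let $\rt^{(r)}(n,H,m)$ be the largest number of copies of $K_r$ in an $n$-vertex $H$-free graph with independence number at most $m$. The following is our main result.

\begin{theorem}\label{thm-main}
Let $r\ge2$, and let $H$ be a complete multipartite graph whose smallest class has size $s$. Suppose that one of the following holds, and define $g$ accordingly:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\chi(H)\ge r+2$ and $a(H)\le r$, in which case $g:=1$;
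\item $\chi(H)=r+1$ and $2\le s\le r$, in which case $g:=\lceil r/(s-1)\rceil$.
\end{enumerate}
Let $\beta:=1/(g+1)$. Then $\rt^{(r)}(n,H,f_\beta(n))=o(n^r)$, and there is $c>0$ such that for large $n$,
\[
\rt^{(r)}\Big(n,H,\,n\exp\big(-c(\log n)^{\beta}(\log\log n)^{\beta-1}\big)\Big)\ge cn^r.
\]
\end{theorem}

For example, if $H=K_{2,\ldots,2}$ has $r+1$ classes, then $\beta=1/(r+1)$. The remaining complete multipartite graphs have no such transition, for simple reasons. If $\chi(H)\le r$, or if $\chi(H)=r+1$ and $s=1$, then the $K_r$-density is already zero for $m=o(n)$. In all other cases $a(H)>r$ (see Lemma~\ref{lem-cherry}), and a join of $r$ graphs of large girth keeps the density positive down to $m=n^{1-\eps}$.

The exponent has a simple explanation. Write $m=ne^{-L}$, and think of an extremal graph as $r$ parts with dense pairs between them and a sparse graph inside each. In case (b), each sparse graph must have degrees $\exp(\Omega(L^2))$, or else its edges are easy to use. If the logarithms of the degrees in $s$ parts are within a factor $o(L)$ of each other, then a counting argument finds $H$. So the parts must occupy $g$ levels, with logarithmic degrees of order $L^2,L^3,\ldots,L^{g+1}$, and the last of these is $O(\log n)$. The construction realises this hierarchy of levels.

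\medskip

\noindent\textbf{Organisation of the paper.} Section~\ref{sec-prelim} collects the tools. Theorem~\ref{thm-join} and its consequences are proved in Section~\ref{sec-join}. The lower bounds in Theorems~\ref{thm-oct} and~\ref{thm-main} are proved in Section~\ref{sec-lower}, and the upper bounds in Section~\ref{sec-upper}. Section~\ref{sec-remarks} discusses what remains open.

\section{Preliminaries}\label{sec-prelim}

We write $[r]:=\{1,\ldots,r\}$, and $\log$ is the natural logarithm. Let $V_1,\ldots,V_r$ be disjoint vertex sets in a graph. A \emph{transversal clique} is a tuple in $V_1\times\cdots\times V_r$ with pairwise adjacent entries. A \emph{$t$-block} is a tuple $(T_1,\ldots,T_r)$ with $T_i\in V_i^t$ such that, for $i\ne j$, every entry of $T_i$ is adjacent to every entry of $T_j$. Repeated entries are allowed. For $r=0$ there is exactly one $t$-block, the empty one. A random partition shows that a graph with $\gamma n^r$ copies of $K_r$ has a vertex partition with at least $\gamma r^{-r}n^r$ transversal cliques.

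We use two standard facts. The first is supersaturation~\cite{ESi}: for fixed $\gamma>0$, an $n$-vertex graph with $(\pi(r)+\gamma)n^2$ edges has $\Omega(n^{r+1})$ copies of $K_{r+1}$. The second is due to Erd\H os~\cite{E59}: for every $h$ there is $\eps>0$ such that, for large $n$, some $n$-vertex graph has no cycle of length at most $h$ and has independence number at most $n^{1-\eps}$. We also need a theorem of Nikiforov.

\begin{theorem}[\cite{N}]\label{thm-nik}
For all $r\ge2$ and $\gamma>0$ there is $c>0$ such that every graph on $N$ vertices with at least $\gamma N^r$ copies of $K_r$ contains a complete $r$-partite graph with classes of size $\lfloor c\log N\rfloor$.
\end{theorem}

We use it in a counting form. It matters that the exponent below is $t^2$, and not $t^r$.

\begin{lemma}\label{lem-blocks}
For all $r\ge2$ and $\gamma>0$ there is $C$ with the following property. If non-empty disjoint sets $V_1,\ldots,V_r$ span at least $\gamma\prod_i|V_i|$ transversal cliques, then for every $t\ge1$ they span at least $e^{-Ct^2}\prod_i|V_i|^t$ $t$-blocks.
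\end{lemma}

\begin{proof}
Let $p\prod_i|V_i|^t$ be the number of $t$-blocks, and let $N:=\lceil e^{Bt}\rceil$ with $B=B(r,\gamma)$ large. Sample $N$ vertices from each $V_i$, uniformly and independently. Regard the samples as the $rN$ distinct vertices of an $r$-partite graph. The expected number of copies of $K_r$ in it is at least $\gamma N^r$, so with probability at least $\gamma/2$ there are at least $\gamma N^r/2$ of them. In that case Theorem~\ref{thm-nik} gives a complete $r$-partite subgraph with classes of size $t$. Its classes lie one in each part, so it yields a $t$-block. Hence $N^{rt}p\ge\gamma/2$.
\end{proof}

The next lemma is a form of Erd\H os's theorem on complete partite hypergraphs~\cite{E64}.

\begin{lemma}\label{lem-box}
Let $\mathcal H\subseteq X_1\times\cdots\times X_r$ have density $\theta$. Sample $h$ elements from each $X_i$, uniformly and independently. Then with probability at least $\theta^{h^r}$, all $h^r$ resulting tuples lie in $\mathcal H$. Consequently, if $\theta^{h^r}>rh^2/\min_i|X_i|$, then $\mathcal H\supseteq A_1\times\cdots\times A_r$ for some sets $A_i$ of size $h$.
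\end{lemma}

\begin{proof}
For the first statement, apply Jensen's inequality to one coordinate at a time. For the second, note that some sample is repeated with probability at most $rh^2/\min_i|X_i|$.
\end{proof}

Finally, let $\mu$ be the uniform probability measure on the unit sphere $S^{d-1}\subseteq\mathbb R^d$.

\begin{theorem}[L\'evy; see {\cite[Theorem 14.1.1]{M}}]\label{thm-levy}
If $\mu(A)\ge1/2$, then the points at Euclidean distance more than $\rho$ from $A$ have measure at most $2e^{-d\rho^2/2}$.
\end{theorem}

\section{Proof of Theorem~\ref{thm-join} and its consequences}\label{sec-join}

We embed the factors of a join one at a time, using a pigeonhole form of dependent random choice (see~\cite{FS,Su}). If one keeps track of the density of $K_r$, as in~\cite{BHS}, then the losses compound from step to step. We keep track of the density of $t$-blocks with $t\approx\sqrt{\log n}$, and the losses then only add up.

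\begin{proof}[Proof of Theorem~\ref{thm-join}]
Let $t:=\lceil\sqrt{\log n}\,\rceil$ and $\gamma':=\gamma r^{-r}k^{-r^2}$. There are a partition $V_1\cup\dots\cup V_r$ and colours $\psi(ij)$ such that the graph $G'$, formed by the edges of colour $\psi(ij)$ between $V_i$ and $V_j$ for all $i<j$, has at least $\gamma'n^r$ transversal cliques. Let $c_r$ be the constant of Lemma~\ref{lem-blocks} for $r$ and $\gamma'/2$, and set $c_{i-1}:=c_i+h+1$ for $i\in[r]$.

Call a set $U$ \emph{homogeneous} if every coloured graph on at most $h$ vertices that has a copy in $G[U]$ also has a copy in $G[U']$, for every $U'\subseteq U$ with $|U'|\ge e^{-c_0t}|U|$. Let $q$ be the number of $k$-edge-coloured graphs on at most $h$ vertices. If $U$ is not homogeneous, we can pass to a subset of relative size at least $e^{-c_0t}$ that contains fewer of these graphs. So every $U$ has a homogeneous subset of size at least $e^{-qc_0t}|U|$.

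Removing such subsets greedily, we partition all but at most $\gamma'n/(2r)$ vertices of each $V_i$ into homogeneous pieces of size at least $\frac{\gamma'}{2r}e^{-qc_0t}n\ge ne^{-C\sqrt{\log n}}$. At least $\gamma'n^r/2$ transversal cliques of $G'$ use only vertices of the pieces. By averaging, there are pieces $U_i\subseteq V_i$ that span at least $\frac{\gamma'}{2}\prod_i|U_i|$ transversal cliques.

Let $F_i$ be a coloured subgraph of $G[U_i]$ on at most $h$ vertices, for each $i\in[r]$. It suffices to find copies of the $F_i$ in the sets $U_i$ that are completely joined to each other in $G'$. We embed $F_r,F_{r-1},\ldots,F_1$ in turn. When $F_r,\ldots,F_{i+1}$ have been embedded, let $W_j\subseteq U_j$, for $j\le i$, be the common neighbourhood in $G'$ of all vertices used so far. We maintain that
\begin{equation}\label{eq-inv}
W_1,\ldots,W_i\ \text{ span at least }\ e^{-c_it^2}\prod_{j\le i}|U_j|^t\ \text{ $t$-blocks of }G'.
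\end{equation}
For $i=r$ this is Lemma~\ref{lem-blocks}.

Suppose that \eqref{eq-inv} holds for some $i\ge1$. Call a $t$-block on $W_1,\ldots,W_{i-1}$ \emph{good} if its entries have at least $e^{-(c_i+1)t}|U_i|$ common $G'$-neighbours in $W_i$. The blocks that are not good extend to at most $e^{-(c_i+1)t^2}\prod_{j\le i}|U_j|^t$ blocks on $W_1,\ldots,W_i$, which is at most half of the number in \eqref{eq-inv}. So there are at least $e^{-(c_i+1)t^2}\prod_{j<i}|U_j|^t$ good blocks. As $U_i$ is homogeneous, the common neighbourhood of each good block contains a copy of $F_i$. There are at most $n^h\le e^{ht^2}$ such copies. Hence one of them serves at least $e^{-c_{i-1}t^2}\prod_{j<i}|U_j|^t$ blocks. Choosing this copy gives \eqref{eq-inv} for $i-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ESS}]
For the lower bound, take a join witnessing $J(n,m)$ and delete vertices until $n$ remain, split evenly among the factors. For the upper bound, let $r:=J(f_{1/2}(n),m)$, which is positive and bounded. Suppose that an $(H_1,\ldots,H_k)$-free graph with independence number at most $m$ has $(\pi(r)+\gamma)n^2$ edges. Fix a colouring that witnesses its freeness. By supersaturation and Theorem~\ref{thm-join} with $h:=\max_i|V(H_i)|$, we obtain an $(H_1,\ldots,H_k)$-free join of $r+1$ of its induced subgraphs, each with at least $f_{1/2}(n)$ vertices. This contradicts the definition of $r$.
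\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-explicit} and Theorem~\ref{thm-even}]
(i) A join of $\lfloor(s-1)/p\rfloor$ graphs without $K_{p+1}$ is $K_s$-free. Conversely, every graph with at least $f_{1/2}(n)$ vertices and independence number at most $m$ contains $K_p$. So both values of $J$ in Corollary~\ref{cor-ESS} equal $\lfloor(s-1)/p\rfloor$.

For (ii) and (iii), we use the upper bound in Corollary~\ref{cor-ESS} with $\omega/2$ in place of $\omega$. Then the chromatic number of each factor of the join tends to infinity. Hence each factor has a subgraph of large minimum degree, and so contains every fixed forest.

(ii) A join of $a(H)$ such factors contains $H$. A join of $a(H)-1$ graphs of girth greater than $|V(H)|$ does not. Theorem~\ref{thm-even} is the case $H=K_{2s}$.

(iii) The lower bounds are the constructions in~\cite[Section 7.2]{KKL}, whose independence number is $O(\sqrt{n\log n})$. For the upper bounds, consider a coloured join of $r$ factors with no $K_3$ in colour $1$. As in Theorem~\ref{thm-join}, we may assume that a single colour is used between any two factors. Suppose that exactly $b$ factors contain an edge of colour $1$. These are joined to all other factors in colour $2$, and each remaining factor contains an edge of colour $2$. Let $q$ be the largest number of remaining factors that are pairwise joined in colour $2$. Then colour $2$ contains $K_{2q+b}$, and $r\le b+R(3,q+1)-1$. Recall that $R(3,j+1)\ge R(3,j)+2$ for $j\ge1$. So $2q+b\le2s-2$ gives $r\le R(3,s)-1$, and $2q+b\le2s-1$ gives $r\le R(3,s)$.
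\end{proof}

\section{Lower bound constructions}\label{sec-lower}

\subsection{Two building blocks}
The first block is the graph of nearly antipodal points on a sphere, which forms one half of the Bollob\'as--Erd\H os graph~\cite{BE}. The choice of parameters follows the approach of~\cite{FLZ}.

\begin{lemma}\label{lem-sphere}
There is a constant $C$ such that for all $K\ge L\ge2$ there are a graph $\Gamma$ on $N\le\exp(CLK\log K)$ vertices and a random set $Y\subseteq V(\Gamma)$ with the following properties.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item $\alpha(\Gamma)\le e^{-L}N$.
\item $\pr[x\in Y]\ge1/3$ for every vertex $x$.
\item $\pr[x,x'\in Y]\le e^{-K}$ for every edge $xx'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho:=1/(15\sqrt K)$ and $d:=\lceil4L/\rho^2\rceil$, so that $1/d\le\rho$. Take a maximal $(1/d)$-separated subset of $S^{d-1}$. It has $m\le(3d)^d$ points. Partition the sphere into $m$ measurable cells, each within distance $1/d$ of its point. Let $N_0:=\lceil2me^L\rceil$, and for each cell $P$ place $\lceil N_0\mu(P)\rceil$ vertices at its point. The number $N$ of vertices satisfies $N_0\le N\le N_0+m\le2N_0$, so $\log N=O(LK\log K)$. Join two vertices if their positions $x,x'$ satisfy $|x+x'|\le6\rho$.

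Consider more than $e^{-L}N$ vertices, and let $S$ be the union of their cells. Then
\[
\mu(S)\ge e^{-L}-m/N_0\ge e^{-L}/2>2e^{-d\rho^2/2}.
\]
Let $S'$ be the set of points within distance $2\rho$ of $S$. Applying Theorem~\ref{thm-levy} to the complement of $S'$ shows that $\mu(S')>1/2$. So $S'$ contains two antipodal points. Each is within $3\rho$ of one of our vertices, and these two vertices are adjacent. This proves (S1).

Let $\xi$ be a standard Gaussian vector in $\mathbb R^d$, and let $Y$ consist of the vertices whose position $x$ satisfies $\langle x,\xi\rangle\ge1/3$. Then (S2) holds. If both ends of an edge lie in $Y$, then $\langle x+x',\xi\rangle\ge2/3$. This has probability at most $\exp(-(2/3)^2/(72\rho^2))\le e^{-K}$.
\end{proof}

The second block removes short cycles. Random sparsification was used for this purpose in Ramsey--Tur\'an theory by R\"odl~\cite{R}.

\begin{lemma}\label{lem-girth}
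Let $\Gamma$ be a graph on $N$ vertices, let $0<\delta<1$, and let $M\ge(4N/\delta)^{16}$. Replace each vertex of $\Gamma$ by a class of $M$ vertices and each edge by a complete bipartite graph. The result has a spanning subgraph $F$ with no $C_3$ or $C_4$, in which any two sets of size at least $\delta M$, taken from adjacent classes, are joined by an edge.
\end{lemma}

\begin{proof}
Keep each edge independently with probability $M^{-7/8}$. The expected number of cycles of length $3$ or $4$ is at most $2N^4M^{1/2}$. So with probability at least $1/2$ there are at most $4N^4M^{1/2}\le\delta M/2$ of them. The probability that no edge joins some two sets of size at least $\delta M/2$ in adjacent classes is at most $N^24^M\exp(-\delta^2M^{9/8}/4)<1/2$. Fix an outcome that is good in both respects. Choose one vertex on each short cycle, and delete all edges at the chosen vertices.
\end{proof}

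\subsection{The hierarchical graph}
In the next construction, each vertex has a type in its own part and a random set of types in every other part. Two vertices in different parts are adjacent if each has the type of the other in its set. The parameters grow so quickly that an edge in a later part has very few common neighbours in the earlier parts. We can therefore afford to delete all dangerous edges.

\begin{lemma}\label{lem-base}
For every $g\ge2$ there is $C$ such that for all large $L$ there is a graph $B$ with a vertex partition $W_1\cup\dots\cup W_g$ satisfying the following.
\begin{enumerate}[label={\rm(B\arabic*)}]
\item $|V(B)|\le\exp(CL^{g+1}(\log L)^g)$.
\item Each $B[W_i]$ has no $C_3$ or $C_4$, and has independence number at most $3e^{-L}|W_i|$.
\item There are at least $3^{-g^2}\prod_i|W_i|$ transversal cliques.
\item For $i<j$, there are no path $aba'$ in $W_i$ and edge $yz$ in $W_j$ such that $y$ is adjacent to $a,b,a'$ and $z$ is adjacent to $a,a'$.
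\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta:=e^{-L}$ and $K_1:=4L$. Given $K_i$, let $\Gamma_i$ and $Y_i$ be as in Lemma~\ref{lem-sphere} for $L$ and $K_i$, and let $N_i:=|V(\Gamma_i)|$. Let $F_i$ be given by Lemma~\ref{lem-girth} for $\Gamma_i$, $\delta$ and $M_i:=\lceil(4N_i/\delta)^{16}\rceil$. Set
\[
W_i:=V(F_i)\qquad\text{and}\qquad K_{i+1}:=\log(|W_1|+\dots+|W_i|)\ge4L.
\]
Then $\log|W_i|=O(LK_i\log K_i)$. By induction $\log|W_i|=O(L^{i+1}(\log L)^i)$, which gives (B1). For $v\in W_i$, let $\tau(v)\in V(\Gamma_i)$ be the vertex whose class contains $v$.

For all $i\ne j$ and $v\in W_i$, let $Y_j(v)\subseteq V(\Gamma_j)$ be an independent copy of $Y_j$. Join $v\in W_i$ to $w\in W_j$ if
\[
\tau(v)\in Y_i(w)\qquad\text{and}\qquad\tau(w)\in Y_j(v).
\]
By (S2), each tuple in $\prod_iW_i$ is a clique with probability at least $3^{-g(g-1)}$. Hence (B3) holds with probability at least $3^{-g(g-1)}-3^{-g^2}$, which is a positive constant.

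It remains to choose the edges inside the parts. For an edge $e$ of $\Gamma_j$, let
\[
X_e:=\{a\in W_1\cup\dots\cup W_{j-1}:e\subseteq Y_j(a)\}.
\]
By (S3) and the choice of $K_j$, the size of $X_e$ is a sum of independent indicators with total mean at most $1$. So $\pr[|X_e|\ge m]\le1/m!$ for every integer $m$. By (B1) and a union bound, with probability $1-o(1)$ as $L\to\infty$ we have $|X_e|\le e^L$ for all $e$. Condition on the sets $Y_j(a)$ with $a\in W_i$ and $i<j$, and assume that this holds.

Call $y\in W_j$ \emph{spoiled for $e$} if, for some $i<j$, there is a path $aba'$ in $F_i$ with
\[
a,a'\in X_e\qquad\text{and}\qquad\tau(a),\tau(b)\in Y_i(y).
\]
As $F_i$ has no $C_4$, the ends $a,a'$ determine $b$. So there are at most $e^{2L}$ paths to consider. For each of them, $\tau(a)\tau(b)$ is an edge of $\Gamma_i$. The sets $Y_i(y)$ have not been exposed, so by (S3) the vertex $y$ is spoiled for $e$ with probability at most $e^{2L}e^{-4L}=\delta^2$. These events are independent for different $y$. Thus a given class of $W_j$ has at least $\delta M_j$ vertices spoiled for $e$ with probability at most $\exp(-\delta M_j)$. There are at most $N_j^3$ pairs consisting of an edge and a class. So with probability $1-o(1)$ this happens for no such pair and no $j$. Fix an outcome for which this and (B3) both hold.

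Let $B[W_j]$ consist of those edges $yz$ of $F_j$ for which neither $y$ nor $z$ is spoiled for $\tau(y)\tau(z)$.

To check (B2), let $S\subseteq W_j$ be independent in $B$. Suppose that $S$ has at least $2\delta M_j$ vertices in each of the two classes belonging to an edge $e$ of $\Gamma_j$. Then it has at least $\delta M_j$ vertices in each that are not spoiled for $e$. These span an edge of $F_j$, which we have kept, a contradiction. By (S1), at most $\delta N_j$ classes contain $2\delta M_j$ or more vertices of $S$. Hence $|S|\le3\delta N_jM_j$.

Finally, consider a configuration as in (B4), and let $e:=\tau(y)\tau(z)$. Both $a$ and $a'$ are adjacent to $y$ and $z$, so $a,a'\in X_e$. As $y$ is adjacent to $a$ and $b$, we have $\tau(a),\tau(b)\in Y_i(y)$. So $y$ is spoiled for $e$, and $yz$ is not an edge of $B$.
\end{proof}

The following lemma shows that (B4) is the right configuration to exclude.

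\begin{lemma}\label{lem-cherry}
Let $H$ be a complete $(r+1)$-partite graph whose classes have size at least $s\ge2$. Let $P_1,\ldots,P_r$ be a partition of $V(H)$, with empty parts allowed, such that no $H[P_i]$ contains $C_3$ or $C_4$. Then there are a set $I\subseteq[r]$ of size $s$ and paths $a_ib_ia_i'$ in $H[P_i]$, for $i\in I$, such that $a_i$ and $a_i'$ are adjacent to $a_j,b_j,a_j'$ for all distinct $i,j\in I$.
\end{lemma}

\begin{proof}
Call a class of $H$ \emph{scattered} if no $P_i$ contains two of its vertices. For each other class, designate one part that contains two of its vertices. A designated part has at most one vertex outside its class, since otherwise it contains $C_4$. In particular, different classes have different designated parts. So if there are $u$ scattered classes, then $u\ge1$ and exactly $u-1$ parts are not designated.

A part that is not designated has at most two vertices from scattered classes, since three would form a triangle. Hence at least $su-2(u-1)\ge s$ designated parts contain a vertex from a scattered class. In each of $s$ such parts, let $b_i$ be that vertex, and let $a_i,a_i'$ be two vertices of the class for which the part was designated.
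\end{proof}

\subsection{Lower bounds in Theorems~\ref{thm-main} and~\ref{thm-oct}}
Let $L:=c_0(\log n)^\beta(\log\log n)^{\beta-1}$ with $c_0>0$ small. As $\beta=1/(g+1)$, we have $L^{g+1}(\log L)^g\le c_0^{g+1}\log n$. So the graphs $\Gamma$ and $B$ used below have at most $\sqrt n$ vertices.

\medskip\noindent\textbf{Case (a) of Theorem~\ref{thm-main}.} Here $H\supseteq K_{r+2}$, and we use the $r$-partite version of the Bollob\'as--Erd\H os graph (see~\cite{BLS,EHSS}). Take $r$ copies of the graph $\Gamma$ from the proof of Lemma~\ref{lem-sphere} with $K=L$. Join vertices in different copies if their positions satisfy $\langle x,y\rangle>9\rho^2$.

The graph $\Gamma$ has no triangle, because $2x=(x+y)+(x+z)-(y+z)$ and $18\rho<2$. Edges $xx'$ and $yy'$ in different copies are never completely joined, because $\langle x+x',y+y'\rangle\le36\rho^2$. So there is no $K_{r+2}$.

Let $x_1,\ldots,x_r$ be independent uniform points of $S^{d-1}$. As $d\to\infty$, the variables $\sqrt d\langle x_i,x_j\rangle$ with $i<j$ converge jointly to independent standard Gaussians. So they all exceed $2$ with probability bounded away from zero. Rounding each $x_i$ to the point of its cell changes the inner products by at most $2/d$, and $2/\sqrt d-2/d>9\rho^2$ since $d=\lceil900L^2\rceil$ and $9\rho^2=1/(25L)$. Each cell $P$ carries at least $\mu(P)N/2$ vertices. Hence there are $\Omega(N^r)$ copies of $K_r$.

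Blow up each vertex into $\lfloor n/(rN)\rfloor$ vertices, and add isolated vertices to reach order $n$. The result is $H$-free, has $\Omega(n^r)$ copies of $K_r$, and has independence number at most $e^{-L}n+r\sqrt n\le e^{-L/2}n$.

\medskip\noindent\textbf{Case (b) of Theorem~\ref{thm-main}.} Let $B$ be as in Lemma~\ref{lem-base}. Assign to each $i\in[r]$ a \emph{level} $\lambda(i)\in[g]$, using each level at most $s-1$ times. Let $G[V_i]$ be the disjoint union of $\lfloor n/(r|W_{\lambda(i)}|)\rfloor$ copies of $B[W_{\lambda(i)}]$. Join parts of the same level completely. Join two vertices in parts of different levels if the vertices of $B$ that they copy are adjacent. Finally, add at most $r\sqrt n$ isolated vertices to $V_1$ to reach order $n$.

By (B2), we have $\alpha(G)\le3e^{-L}n+r\sqrt n\le e^{-L/2}n$. By (B3) and the first statement of Lemma~\ref{lem-box}, applied with $h=s-1$, there are $\Omega(n^r)$ copies of $K_r$.

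Suppose that $G$ contains $H$. Apply Lemma~\ref{lem-cherry} to the partition of $H$ induced by $V_1,\ldots,V_r$. Among the $s$ indices in $I$ there are $i,j$ with $\lambda(i)<\lambda(j)$. The path $a_ib_ia_i'$ lies in one copy of $B[W_{\lambda(i)}]$, so it corresponds to a path in $B$. Together with the edge $yz$ corresponding to $a_jb_j$, it violates (B4). So $G$ is $H$-free.

\medskip\noindent\textbf{Theorem~\ref{thm-oct}.} Take the graph just constructed for $r=s=2$, on $\lceil n/(r-1)\rceil$ vertices. It has two parts $V_1,V_2$ and $\Omega(n^2)$ edges. Form its join with $r-2$ graphs of about the same order that have no $C_3$ or $C_4$ and have independence number at most $n^{1-\eps}$. The resulting $n$-vertex graph has $(\pi(r-1)+\Omega(1))n^2$ edges and the required independence number. It is split into $r$ parts with no $C_3$ or $C_4$. If it contained $H$, then Lemma~\ref{lem-cherry} would give $I=[r]$, and the paths in $V_1$ and $V_2$ would violate (B4).

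For the lower bound at $m=f_{1/3}(n)$, take a join of $r-1$ graphs with no $C_3$ or $C_4$ and with independence number at most $n^{1-\eps}$. It is $H$-free by Lemma~\ref{lem-cherry}, applied with one empty part. \qed

\section{Upper bounds}\label{sec-upper}

In case (a) of Theorem~\ref{thm-main}, the upper bound follows from Theorem~\ref{thm-join}. Indeed, if $\alpha(G)\le f_{1/2}(n)$, then each $G[U_i]$ contains every fixed forest, and $a(H)\le r$. Case (b) rests on the following lemma.

\begin{lemma}\label{lem-upper}
Let $g\ge2$, $h\ge1$ and $0\le s\le r$ be integers with $(g-1)(s-1)<r$. For every $C\ge1$ there is $C'$ such that the following holds for large $n$ and $t:=\lceil(\log n)^{1/(g+1)}\rceil$. Let $G$ be a graph with $\alpha(G)\le e^{-C't}n$. Let $V_1,\ldots,V_r$ be disjoint vertex sets of size at most $n$ that span at least $e^{-Ct^2}n^{rt}$ $t$-blocks. Then there are sets $A_i\subseteq V_i$ of size $h$, completely joined to each other, and $s$ further vertices of $\bigcup_iV_i$ that are adjacent to all of $\bigcup_iA_i$.
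\end{lemma}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm-main} and~\ref{thm-oct}]
In case (b) we have $g=\lceil r/(s-1)\rceil\ge2$ and $(g-1)(s-1)<r$. Suppose that $G$ has $n$ vertices and at least $\gamma n^r$ copies of $K_r$. Choose a partition with at least $\gamma r^{-r}n^r$ transversal cliques. Each part then has linear size. By Lemma~\ref{lem-blocks}, there are at least $e^{-Ct^2}n^{rt}$ $t$-blocks for some $C=C(r,\gamma)$. If $\alpha(G)\le f_\beta(n)$ and $n$ is large, then Lemma~\ref{lem-upper} with $h=|V(H)|$ gives a copy of $H$.

The upper bound in Theorem~\ref{thm-oct} follows by supersaturation, since $s=r$ gives $g=2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-upper}]
We use induction on $s$. The case $r=0$ is trivial, so let $r\ge1$. Each transversal clique is the tuple of first entries of at most $n^{r(t-1)}$ blocks. So there are at least $e^{-Ct^2}n^r$ transversal cliques. As $t^2=o(\log n)$, the case $s=0$ follows from Lemma~\ref{lem-box}.

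Now let $s\ge1$. Set $\eta:=1/(36r^2h^r)$, and choose an integer $\Lambda$ with
\begin{equation}\label{eq-Lambda}
\Lambda\ge4C,\qquad\eta^{g-1}\Lambda\ge3,\qquad\eta\Lambda\ge2(r+1)(C+2).
\end{equation}
Note that $(g-1)(s-2)<r-1$. Let $C'\ge C+2$ be at least the constant given by induction for $r-1$, $s-1$ and $C+h\Lambda+1$. Below, $o(1)$ refers to $n\to\infty$, and we use $\log n\le t^{g+1}$ freely.

\medskip\noindent\textbf{Step 1: the scale of an edge.}
For every vertex set $S$, fix an edge-maximal spanning subgraph $M(S)$ of $G[S]$ with maximum degree at most $h$. By maximality, the vertices of degree less than $h$ in $M(S)$ induce a subgraph of $G$ with maximum degree less than $h$. So there are at most $h\alpha(G)$ of them.

For $R\in\prod_{j\ne i}V_j^t$, let $S_i(R)$ be the set of vertices in $V_i$ adjacent to all entries of $R$. For an edge $e$ inside $V_i$, define
\[
w(e):=n^{-(r-1)t}\,\Big|\Big\{R\in\prod_{j\ne i}V_j^t:\ e\in M(S_i(R))\Big\}\Big|.
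\]
If $w(e)>0$, the \emph{scale} of $e$ is the integer $k\ge1$ with $2^{-k}<w(e)\le2^{1-k}$. The weights of the edges at any vertex sum to at most $h$. Therefore
\begin{equation}\label{eq-deg}
\text{every vertex lies in at most $h2^k$ edges of scale at most $k$.}
\end{equation}
Call a scale $k$, and any edge of that scale, \emph{low} if $k\le\Lambda t^2$, \emph{middle} if $\Lambda t^2<k\le2\log_2n$, and \emph{high} otherwise.

Let $(T_1,\ldots,T_r)$ be a uniformly random $t$-block. Let $a_i$ be the first entry of $T_i$, let $R_i:=(T_j)_{j\ne i}$, and let $M_i:=M(S_i(R_i))$. We shall use that
\begin{equation}\label{eq-prob}
\text{an event that consists of at most $pn^{rt}$ blocks has probability at most $pe^{Ct^2}$.}
\end{equation}

\begin{claim}\label{cl-middle}
We may assume that, for each $i$, the vertex $a_i$ lies in a middle edge of $M_i$ with probability at least $1-\frac1{8r}-o(1)$.
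\end{claim}

\begin{proof}
By \eqref{eq-prob}, the probability that $|S_i(R_i)|<e^{-(C+1)t}n$ is at most $e^{-t^2}$. Given $R_i$, the vertex $a_i$ is uniform in $S_i(R_i)$. So $a_i$ has degree less than $h$ in $M_i$ with probability at most $e^{-t^2}+he^{(C+1-C')t}=o(1)$.

A high edge has weight at most $2\cdot2^{-k/2}\cdot2^{-k/2}\le2n^{-1}2^{-\Lambda t^2/2}$. Sum this over the at most $n^t$ choices of $T_i$ and the at most $n$ edges at $a_i$. We find that $a_i$ lies in a high edge of $M_i$ for at most $2\cdot2^{-\Lambda t^2/2}n^{rt}$ blocks. By \eqref{eq-Lambda} and \eqref{eq-prob}, this has probability $o(1)$.

It remains to consider the event that $a_i$ lies in $h$ low edges of $M_i$. Suppose that it has probability at least $1/(8r)$. There are at most $n^t$ choices of $T_i$. Given $T_i$, by \eqref{eq-deg} there are at most $(h2^{\Lambda t^2})^h$ choices for the set $A_i$ of $M_i$-neighbours of $a_i$. So one choice of $T_i$ and $A_i$ occurs together with at least $e^{-(C+h\Lambda+1)t^2}n^{(r-1)t}$ tuples $R_i$. Each of these is a $t$-block on the other $r-1$ parts, and it lies in the common neighbourhood of $A_i\cup\{a_i\}$. Apply the induction hypothesis inside this common neighbourhood. It gives sets $A_j$ for $j\ne i$ and $s-1$ further vertices. Adding $A_i$ and $a_i$ proves the lemma in this case.
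\end{proof}

\noindent\textbf{Step 2: many cliques have many extensions.}
Let $u:=\lceil t/(8r)\rceil$ and $\zeta:=e^{-(C+1)t^2}$. For $a\in V_i$ and $\mathbf v\in\prod_{j\ne i}V_j$, call $(a,\mathbf v)$ \emph{$k$-rich} if there are at least $\zeta2^{k(1-1/u)}$ edges $ab$ of scale $k$ such that $b$ is adjacent to all entries of $\mathbf v$. Call $(a,\mathbf v)$ \emph{poor} if it is not $k$-rich for any middle scale $k$.

\begin{claim}\label{cl-rich}
For each $i$, the pair $(a_i,(a_j)_{j\ne i})$ is poor with probability at most $\frac1{4r}+o(1)$.
\end{claim}

\begin{proof}
View $R_i$ as a sequence of columns $\mathbf v_1,\ldots,\mathbf v_t\in\prod_{j\ne i}V_j$, so that $\mathbf v_1=(a_j)_{j\ne i}$. Let $Z$ be the number of $\ell\in[t]$ for which $(a_i,\mathbf v_\ell)$ is poor. We first count the blocks for which $Z\ge u$ and $a_i$ lies in a middle edge of $M_i$.

Fix $T_i$, and hence $a=a_i$. Fix also a middle scale $k$ and a set of $u$ columns. For an edge $e=ab$ of scale $k$, let $q(e)n^{r-1}$ be the number of $\mathbf v$ such that $(a,\mathbf v)$ is poor and $b$ is adjacent to all entries of $\mathbf v$. Double counting gives
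\[
\sum_eq(e)\le\zeta2^{k(1-1/u)}.
\]
Consider the tuples $R_i$ for which $e\in M_i$ and the $u$ chosen columns all form poor pairs with $a$. In such a tuple, $b$ is adjacent to all entries of every column. So their number is at most $n^{(r-1)t}$ times
\[
\min\{w(e),q(e)^u\}\le w(e)^{1-1/u}q(e)\le2\cdot2^{-k(1-1/u)}q(e).
\]
The sum of this bound over $e$ is at most $2\zeta$. Now sum over $T_i$, $k$ and the set of columns. We have counted at most $2^{t+2}\zeta n^{rt}\log_2n$ blocks, and by \eqref{eq-prob} these have probability $o(1)$.

Together with Claim~\ref{cl-middle}, this gives $\pr[Z\ge u]\le\frac1{8r}+o(1)$. Permuting the columns of $R_i$ preserves the distribution of the block. So the probability that $(a_i,\mathbf v_1)$ is poor equals
\[
\frac{\mathbb EZ}{t}\le\frac{u-1}{t}+\pr[Z\ge u]\le\frac1{4r}+o(1).\qedhere
\]
\end{proof}

With probability at least $1/2$, none of the $r$ pairs in Claim~\ref{cl-rich} is poor. So at least $\frac12e^{-Ct^2}n^r$ transversal cliques have this property. There are at most $2\log_2n$ middle scales. Hence there are middle scales $k_1,\ldots,k_r$ and a family $\mathcal K$ of at least $\zeta n^r$ transversal cliques $(a_1,\ldots,a_r)$, in each of which $(a_i,(a_j)_{j\ne i})$ is $k_i$-rich for every $i$.

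\medskip\noindent\textbf{Step 3: $s$ parts have comparable scales.}
Relabel the parts so that $k_1\le\dots\le k_r$. We claim that $k_{i+s-1}\le\eta tk_i$ for some $i\le r-s+1$. Otherwise, since $1+(g-1)(s-1)\le r$, we obtain from \eqref{eq-Lambda} that
\[
k_r\ge(\eta t)^{g-1}k_1>\eta^{g-1}\Lambda t^{g+1}\ge3\log n>2\log_2n,
\]
a contradiction. So there is a set $I$ of $s$ indices such that, with $k:=\min_{i\in I}k_i$, we have $k_i/u\le8r\eta k$ for all $i\in I$.

Say that $(b_i)_{i\in I}\in\prod_{i\in I}V_i$ \emph{extends} $(a_1,\ldots,a_r)\in\mathcal K$ if, for each $i\in I$, the pair $a_ib_i$ is an edge of scale $k_i$ and $b_i$ is adjacent to every $a_j$ with $j\ne i$. By richness, each clique in $\mathcal K$ has at least $\zeta^s2^{-8r^2\eta k}\prod_{i\in I}2^{k_i}$ extensions. There are at most $n^s$ tuples $(b_i)_{i\in I}$. So one of them extends every clique in a family $\mathcal H\subseteq\mathcal K$ with
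\[
|\mathcal H|\ge\zeta^{s+1}2^{-8r^2\eta k}\,n^{r-s}\prod_{i\in I}2^{k_i}.
\]
For $i\in I$, the $i$-th entry of a clique in $\mathcal H$ is joined to $b_i$ by an edge of scale $k_i$. By \eqref{eq-deg}, and adding dummy elements if needed, we have $\mathcal H\subseteq X_1\times\dots\times X_r$, where $|X_i|=h2^{k_i}$ for $i\in I$ and $|X_j|=n$ for $j\notin I$. All these sets have size at least $2^{k/2}$, because $k\le2\log_2n$.

By \eqref{eq-Lambda} and $k>\Lambda t^2$, we have $h^{-s}\zeta^{s+1}\ge e^{-(r+1)(C+2)t^2}\ge2^{-\eta k}$. So the density $\theta$ of $\mathcal H$ in this product is at least $2^{-9r^2\eta k}$. By the choice of $\eta$,
\[
\theta^{h^r}\ge2^{-k/4}>rh^22^{-k/2}.
\]
Lemma~\ref{lem-box} now gives sets $A_i\subseteq V_i$ of size $h$ with $A_1\times\dots\times A_r\subseteq\mathcal H$. They are completely joined to each other. Each of the $s$ vertices $b_i$ is adjacent to all of $A_1\cup\dots\cup A_r$, and in particular lies outside this union. This completes the proof.
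\end{proof}

\section{Concluding remarks}\label{sec-remarks}

\subsection{The factors of $\log\log n$}
We have determined the critical exponents, but in every case the upper and lower bounds on $\log(n/m)$ differ by a power of $\log\log n$. For $K_4$, this is the gap between~\cite{FLZ} and~\cite{Su}, which we do not close. In case (b) of Theorem~\ref{thm-main}, the loss comes only from the factor $\log K$ in Lemma~\ref{lem-sphere}.

\begin{problem}
Does Lemma~\ref{lem-sphere} hold with $N\le\exp(CLK)$?
\end{problem}

\subsection{Other graphs and other exponents}
Theorem~\ref{thm-oct} locates the point where the density reaches $\pi(r-1)$. It does not give the density just before that point, nor does it exclude further drops at smaller exponents. By Theorem~\ref{thm-join}, no graph $H$ with $a(H)\le r$ has a critical exponent above $1/2$ for the density of $K_r$.

\begin{problem}
Which exponents occur for general graphs $H$? Is every critical exponent the reciprocal of an integer? Do infinitely many exponents occur already for the density of edges?
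\end{problem}

\subsection{A triangle versus a clique}
Erd\H os, Hajnal, Simonovits, S\'os and Szemer\'edi~\cite{EHSSS} conjectured that the first formula in Corollary~\ref{cor-explicit}(iii) holds for $m=o(n)$. We do not settle this. Our result shows that, for each fixed $s$, any counterexample would have independence number at least $n\exp(-O(\sqrt{\log n}))$.

\end{document}
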